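\documentclass[11pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\bbox}{\vrule height7pt width4pt depth1pt}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}

\begin{document}
\title{On sets of $n$ points in general position whose lines can be pierced by $(1+c)n$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a set of $n$ points in the plane, no three collinear, and let $R$ be a set disjoint from $P$ that meets every line determined by $P$. We show that if $n$ is large and $|R|\le(1+c)n$, where $c>0$ is an absolute constant, then $P$ lies in a coset of a subgroup of order at most $|R|$ on a cubic curve. If $|R|=n$, then the curve contains $R$ as well. This proves a conjecture of Mili\'cevi\'c for all large $n$. We also show that the conjecture is false for $n=6$.
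\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in \emph{general position} in the plane, meaning that no three are collinear. We say that a set $R$ \emph{pierces} $P$ if it is disjoint from $P$ and meets every line through two points of $P$. Erd\H os and Purdy \cite{EP78} asked how small such a set can be. For $n>4$ the answer is $n$. The lower bound was proved by Ackerman, Buchin, Knauer, Pinchasi, and Rote \cite{ABKPR08}, and again in \cite{M18,PP20}. It is attained by a regular $n$-gon and the $n$ points at infinity on its sides and diagonals. Mili\'cevi\'c proposed the following description of the extremal sets.

\begin{conjecture}[\cite{M18}]\label{conj}
If $P$ is a set of $n$ points in general position and $R$ is a set of $n$ points that pierces $P$, then some cubic curve contains $P\cup R$.
\end{conjecture}

The case where $R$ is collinear goes back to Jamison \cite{J86}. Keller and Pinchasi \cite{KP20} proved the conjecture when the line through any $x,y\in P$ has a point of $R$ outside the segment $xy$. Bhore and Swanepoel \cite{BS26} recently proved it for $n=5$, and when $P$ lies on a conic. Makhul and Pinchasi \cite{MP21} showed that if $P\cup R$ is already known to lie on a cubic, $n$ is large, and $|R|<3n/2$, then $P$ lies in a coset of a finite subgroup.

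To state our result we recall the group law (see \cite[Sections 2 and 7]{GT13}). Call a real cubic $C$ \emph{admissible} if it is irreducible, or is the union of a non-degenerate conic and a line. In the first case put $\Gamma=\Lambda=C$. In the second let $\Gamma$ be the conic and $\Lambda$ the line. Let $\Gamma^\circ$ and $\Lambda^\circ$ be the sets of real points of $\Gamma$ and $\Lambda$ that are non-singular on $C$. Both are copies of one abelian group $G$, and for $a,b\in\Gamma^\circ$ the line $ab$ (the tangent, if $a=b$) meets $C$ for the third time at the point $-a-b$ of $\Lambda^\circ$. An equation $2x=g$ has at most four solutions in $G$.

Our main result needs no assumption on the position of $R$, and allows a linear number of additional points.

\begin{theorem}\label{main}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $P$ be a set of $n\ge n_0$ points in general position, pierced by a set $R$ with $|R|\le(1+c)n$. Then there are an admissible cubic $C$, a finite subgroup $H$ of $G$, and $x\in G$, such that $P$ is contained in the coset $x+H$ of $\Gamma^\circ$, and $R$ contains the coset $-2x+H$ of $\Lambda^\circ$.

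In particular, if $|R|=n$, then $P$ and $R$ are equal to these cosets and $P\cup R\subset C$.
\end{theorem}

Some condition on $n$ is necessary.

\begin{theorem}\label{six}
Conjecture \ref{conj} is false for $n=6$.
\end{theorem}

Theorem \ref{main} also bears on sets with few directions. Jamison \cite{J86} showed that $n$ points in general position with only $n$ directions form an affinely regular polygon, and Pilatte \cite{P18} treated $n+1$ directions. An extension to $n+O(\sqrt n)$ directions is reported in \cite{MP21}, where it is credited to Pinchasi and Polyanskii, and independently to Pilatte. We obtain a linear range.

\begin{corollary}
If $n\ge n_0$ points in general position determine exactly $m\le(1+c)n$ directions, then they are vertices of an affine image of a regular $m$-gon.
\end{corollary}

Indeed, let $R$ be the set of these directions. Then $\Lambda$ must be the line at infinity and $R=-2x+H$. Since $G$ has a large finite subgroup, $\Gamma$ is an ellipse and $x+H$ is an affinely regular $m$-gon.

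Both Theorem \ref{main} and its corollary fail for $c=1/2$, as is shown by two regular $(n/2)$-gons inscribed generically in one circle \cite{MP21}. The linear range is therefore of the right order. We do not determine the best $c$ or an explicit $n_0$, and we leave Conjecture \ref{conj} open for $7\le n<n_0$.

The proof of Theorem \ref{main} has three steps. We first show that a positive proportion of the dual arrangement looks locally like one of two periodic tilings. This starts with a discharging argument in the spirit of \cite{ABKPR08}. Next, following Green and Tao \cite{GT13}, we use Chasles' theorem to fit a cubic to each such patch, and we show that many patches share one cubic. Finally, we show that this cubic contains all of $P$. The structure theorem of \cite{GT13} does not apply here, because pairs of points of $R$ may span quadratically many ordinary lines. The main new tools are Lemma \ref{fold}, which is used in the first and third steps, and Lemma \ref{glue}.

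\section{Proof of Theorem \ref{main}}

If the theorem fails, there is a sequence of counterexamples with $n\to\infty$ and $|R|\le n+o(n)$. Asymptotic notation refers to this sequence, and we pass to subsequences freely.

We work in the real projective plane and identify each point with its dual line. Thus a line is said to belong to a curve when its dual point does. The lines of $P$ are \emph{blue} and those of $R$ are \emph{red}. The blue lines form a simple arrangement $\A$ with $V=\binom n2$ vertices and $V+1$ faces. Writing $|f|$ for the number of edges of a face $f$, we have
\begin{equation}\label{euler}
\sum_f (4-|f|)=4.
\end{equation}

\subsection{The faces of the blue arrangement}

Assign to each vertex of $\A$ one red line through it. The $n-1$ vertices on a blue line receive distinct red lines. Call the points where the other $|R|-n+1$ red lines cross it \emph{exceptional}. There are $o(n^2)$ exceptional points, and only $o(n^2)$ pairs consisting of a blue line and another line cross at them. A face is \emph{clean} if its boundary has no exceptional point, and \emph{dirty} otherwise. There are $o(n^2)$ dirty faces.

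The line assigned to a vertex passes through two opposite corners there. We call these corners \emph{red} and the other two \emph{plain}. An edge of a face is \emph{even} if its two corners have the same type, and \emph{odd} otherwise. Both types are reversed across the edge, so its parity is the same from both sides.

In a clean face, the red lines are diagonals that match the red corners in pairs. So a clean triangle has only plain corners. A clean quadrilateral is either \emph{empty} (no diagonal), \emph{crossed} (two diagonals), or \emph{split} (one diagonal). All its edges are even in the first two cases and odd in the third. A clean pentagon is either \emph{empty} or has at least two odd edges.

\begin{claim}\label{tri}
Let $xyz$ be a triangular face, and suppose that the faces $f$ and $g$ across $xy$ and $xz$ are clean. The red line through $x$ cannot cut off just the corner $y$ from $f$ and also just the corner $z$ from $g$. In particular, no triangle is adjacent to two crossed quadrilaterals.
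\end{claim}

\pf Otherwise both diagonals end on the blue line $yz$, and hence at the same point. They then make up the whole red line, which therefore meets only four blue lines. \bbox

\medskip
Call a face \emph{standard} if it is a split quadrilateral, or if it is clean and has at most six edges, all of them even.

\begin{claim}\label{standard}
The non-standard faces have $o(n^2)$ edges in total.
\end{claim}

\pf Leave a non-quadrilateral face through an edge, and cross quadrilaterals from side to opposite side until another non-quadrilateral face is reached. We call this walk a \emph{ladder}. It runs between two blue lines. If both its ends are triangles, then it crosses all the other blue lines. Each quadrilateral is on two ladders, so there are $O(n)$ ladders of this kind.

A \emph{spike} of a face $f$ with $|f|\ge5$ is a ladder from $f$ to a triangle in which all faces after $f$ are clean. It crosses only even edges. Its quadrilaterals are alternately crossed and empty, and the last one, if there is any, is crossed. Let $s(f)$ be the number of spikes of $f$, and put $e(f)=3(|f|-4)-s(f)$. All but $o(n^2)$ of the ladders leaving triangles are reversed spikes, so (\ref{euler}) gives
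\[
\sum_{|f|\ge5}e(f)\le o(n^2).
\]
Let $\mathcal O$ consist of the clean non-empty pentagons and all faces with at least six edges. For $f\in\mathcal O$, the number $e(f)$ is at least the number of even edges of $f$ that do not start a spike. Put $E=\sum_{f\in\mathcal O}e(f)$, and let $p_i$ be the number of empty pentagons with $i$ spikes. Then
\begin{equation}\label{E}
E\le p_4+2p_5+o(n^2).
\end{equation}

Suppose that three consecutive edges of an empty pentagon $D_0$ start spikes, and let $\ell$ be the line of the middle edge. Choose a direction on $\ell$. Let $D_0,D_1,\dots$ be the consecutive faces along one side of $\ell$ in this direction, and let $U_i$ be the face opposite $D_i$ across $\ell$. For some $m$, the faces $D_0,\dots,D_m$ form a spike. The corners of $U_i$ on $\ell$ are red for even $i\le m$ and plain for odd $i\le m$. The face $U_0$ lies on the middle spike, so it is a crossed quadrilateral.

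Let $j\ge1$ be least such that $U_j$ is neither a clean quadrilateral nor an empty pentagon. By Claim \ref{tri}, applied to $D_m$, we have $j\le m$. The face $U_j$ is not a clean triangle, since then $U_{j-1}$ and $D_j$ would both be crossed quadrilaterals. So either $U_j\in\mathcal O$, or $U_j$ is dirty with at most five edges. The edge between $U_j$ and $U_{j-1}$ is even. The ladder from $U_j$ through this edge is not a spike: it stops at an empty pentagon, or reaches the face that plays the role of $U_j$ for the opposite direction. We charge this edge of $U_j$.

The charged edge of $U_j$, together with its endpoint on $\ell$, determines $\ell$, the direction, and $D_0$. So each edge of a face is charged at most twice. A pentagon with four spikes makes four charges, and one with five spikes makes ten. Hence $4p_4+10p_5\le2E+o(n^2)$, and (\ref{E}) yields $E=o(n^2)$.

For $|f|\ge7$ we have $e(f)\ge2|f|/7$. So, apart from faces with $o(n^2)$ edges in total, every face is standard or is a \emph{special pentagon}, by which we mean a clean non-empty pentagon with three spikes. It has consecutive red corners $v_0,v_1,v_2,v_3$, diagonals $v_0v_2$ and $v_1v_3$, spikes at the three edges between these corners, and two odd edges meeting at a plain corner. It remains to show that a special pentagon $\Pi$ cannot share vertices only with standard faces and special pentagons.

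Suppose that it does. In all these faces the two edges at a plain corner have the same parity. Hence the face $\Phi$ opposite $\Pi$ at $v_3$ has an odd edge and an even edge at $v_3$, and is a special pentagon. Let $\ell$ be the line $v_3v_2$. Let $D_0=\Pi,D_1,\dots$ be the faces along $\ell$ in the direction from $v_3$ to $v_2$, and let $U_i$ be opposite $D_i$. The $D_i$ follow the spike of $\Pi$ through $v_1v_2$, and $U_0,U_1,\dots$ follow a spike of $\Phi$.

By Claim \ref{tri}, applied with $x=v_3$, the face $U_0$ is not a triangle. So it is an empty quadrilateral, and $U_1$ is crossed. Take the least $i\ge1$ for which $D_i$ or $U_i$ is a triangle. The face opposite this triangle across $\ell$ is a crossed quadrilateral. If $i\ge2$, then so is its predecessor in its own spike, contrary to Claim \ref{tri}. Thus $D_1$ is a triangle, adjacent to a crossed quadrilateral across the line $v_2v_3$. By symmetry it is adjacent to another across $v_0v_1$. This contradicts Claim \ref{tri}. \bbox

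\subsection{Finding periodic patches}

A \emph{triangular grid} of size $m$ consists of distinct points $a_i,b_j,c_k$, where $|i|,|j|,|k|\le m$, such that whenever $i+j+k=0$ the points $a_i,b_j,c_k$ lie on a line containing no other point of the grid. The next claim is essentially from \cite[Section 4]{GT13}. It uses Chasles' theorem: if two triples of lines meet in nine distinct points, then a cubic through eight of these points contains the ninth.

\begin{claim}\label{chasles}
A triangular grid of size $m\ge5$ lies on a cubic. If the $a_i$ and $b_j$ are blue, then the cubic is admissible, the $a_i$ and $b_j$ are in $\Gamma^\circ$, and the $c_k$ are in $\Lambda^\circ$.
\end{claim}

\pf For $i+j+k=0$, Chasles' theorem applies to the nine points $a_{i'},b_{j'},c_{k'}$ whose indices differ by at most $1$ from $i,j,k$ respectively. Take a cubic through $a_2$ and eight of the points for $(0,0,0)$. It contains the ninth. The triples $(1,-1,0)$, $(1,0,-1)$, $(0,1,-1)$, $(0,-1,1)$, $(-1,1,0)$ give in turn $b_{-2},c_{-2},b_2,c_2,a_{-2}$. If the cubic contains all points with indices in $[-t,t]$, where $2\le t<m$, then $(t,-1,1-t)$ gives $a_{t+1}$, and the other five new points follow symmetrically.

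Eleven blue points cannot lie on three lines, so in the second statement the cubic is admissible. If it is irreducible, three distinct collinear points on it are non-singular. If it is reducible, each collinear triple of the grid has either one or three points on $\Lambda$. Three is impossible, since a disjoint triple would then have none. So each triple has two points in $\Gamma^\circ$ and one in $\Lambda^\circ$. If $a_i\in\Lambda$, then $b_j,c_k\notin\Lambda$ for $j,k$ near $-i/2$, and hence $a_{i\pm1}\in\Lambda$. All the $a_i$ would then be collinear. The same holds for the $b_j$. \bbox

\medskip
By B\'ezout's theorem, ten points of $\Gamma$ determine $\Gamma$.

An \emph{$m$-grid} in a simple arrangement is a $2m\times2m$ array of quadrilateral faces, formed by lines $u_{-m},\dots,u_m$ and $v_{-m},\dots,v_m$. Its center is $u_0\cap v_0$. The following lemma is proved in Section \ref{sec:fold}.

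\begin{lemma}\label{fold}
Let $\F$ and $\T$ be disjoint families of lines that together form a simple arrangement, with $|\F|=\Theta(n)$ and $|\T|=O(n)$. The lines of $\F$ cut the lines of $\T$ into \emph{arcs}. Assume the following.
\begin{enumerate}
\item[(i)] There are pairwise disjoint triangular faces, called \emph{contacts}, each bounded by two lines of $\F$ and one of $\T$, whose corners include all but $o(n^2)$ of the crossings between $\F$ and $\T$.
\item[(ii)] Some $o(n^2)$ arcs are \emph{marked}, and there are $\Omega(n^2)$ crossings between marked arcs.
\end{enumerate}
Then for every fixed $m$ and all large $n$:
\begin{enumerate}
\item[(a)] the arrangement of $\F$ has $\Omega(n^2)$ vertices that are centers of $m$-grids;
\item[(b)] there are distinct lines $a_i,b_j\in\F$ and $c_k\in\T$, where $|i|,|j|,|k|\le m$, such that $a_i,b_j,c_k$ bound a contact whenever $i+j+k=0$.
\end{enumerate}
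\end{lemma}

To apply the lemma we perturb the lines slightly. The three lines through a non-exceptional vertex of $\A$ then bound a small triangle, and the contacts will be triangles of this kind. Thus (b) gives a triangular grid among the original points.

Call a clean hexagon \emph{full} if its red diagonals are its three main diagonals. Call a vertex \emph{$L$-regular} if the faces within distance $100L$ of it, in the graph of $\A$, are either all split quadrilaterals, or all clean triangles and full hexagons.

\begin{claim}\label{regular}
For some $L=L(n)\to\infty$ there are $\Omega(n^2)$ vertices that are $L$-regular.
\end{claim}

\pf For fixed $L$, only $o(n^2)$ vertices lie within distance $100L$ of a given set of $o(n^2)$ edges. The same then holds if $L\to\infty$ slowly enough.

By Claim \ref{standard}, the standard faces contain $V-o(n^2)$ red diagonals. Let $Y$ be the number of crossing pairs among them. A full hexagon has as many crossing pairs as diagonals. Any other standard face with a diagonal has fewer.

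\medskip\noindent{\bf Case 1.} $Y=V-o(n^2)$. Then all but $o(n^2)$ of the diagonals lie in full hexagons, so there are $V/3-o(n^2)$ full hexagons. The other faces number $2V/3+o(n^2)$ and have $2V+o(n^2)$ edges. Hence the faces that are neither full hexagons nor clean triangles have $o(n^2)$ edges in total, and the claim follows.

\medskip\noindent{\bf Case 2.} $V-Y=\Omega(n^2)$. Let $\F=P$ and $\T=R$, with a contact at each non-exceptional vertex. Mark all arcs except the sides of contacts and the diagonals of standard faces. There are $2V+o(n^2)$ arcs, so $o(n^2)$ are marked. The remaining $\binom{|R|}2-Y=\Omega(n^2)$ red crossings are between marked arcs. By Lemma \ref{fold}(a), $\A$ has $\Omega(n^2)$ centers of $100$-grids, and all but $o(n^2)$ of these grids are clean. In a clean grid either all faces are split, or they are alternately empty and crossed.

The second pattern is impossible. After reflecting the indices if necessary, $u_i\cap v_j$ lies on a red line $r_{i+j}$ when $i+j$ is even, and on a red line $r'_{i-j}$ when $i+j$ is odd. Each of the four choices of parities for $i$ and $j$ gives a triangular grid of size $20$. By Claim \ref{chasles} and B\'ezout's theorem, the four cubics have the same $\Gamma$. For a red point $r$ of these grids, let $\sigma_r$ be the involution of $\Gamma$ that exchanges points collinear with $r$. Then
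\[
\sigma_{r_2}\sigma_{r_0}:\ u_i\mapsto u_{i+2},\ v_j\mapsto v_{j+2},\qquad
\sigma_{r'_3}\sigma_{r'_1}:\ u_i\mapsto u_{i+2},\ v_j\mapsto v_{j-2}
\]
for $|i|,|j|\le2$. These maps are both translations of a cubic, or both projective maps of a conic. They agree at three points, so they are equal. This gives $v_2=v_{-2}$, which is false.

So there are $\Omega(n^2)$ split quadrilaterals. A standard face adjacent to a split quadrilateral has an odd edge, and is therefore split as well. The claim now follows from Claim \ref{standard}. \bbox

\subsection{Fitting many points into one cubic curve}

Fix $L$ as in Claim \ref{regular}, with $L=o(n)$, and let $v$ be $L$-regular. The two \emph{segments} of $v$ are the parts of its blue lines that extend $L$ edges to either side of $v$. We claim that there is an admissible cubic $C(v)$ such that every blue line meeting these segments is in $\Gamma^\circ$, and every red line meeting them is in $\Lambda^\circ$.

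If $v$ is surrounded by split quadrilaterals, then the blue lines near $v$ form a square grid and the red lines are parallel diagonals of it. This is a triangular grid of size $3L$, and Claim \ref{chasles} applies. From $a_{i+1}+b_0=a_i+b_1$ we also see that the blue lines crossing a segment form, in order, an arithmetic progression in $G$.

Otherwise, triangles and hexagons alternate around every vertex near $v$. The arrangement there is combinatorially the trihexagonal tiling. In the plane $x+y+z=\frac12$ this tiling has blue lines $x=i$, $y=j$, $z=k$, and red lines $x=i+\frac12$, $y=j+\frac12$, $z=k+\frac12$, for integers $i,j,k$. Any two blue families form a triangular grid of size $3L$ with the red family in the third direction. The three resulting cubics have the same $\Gamma$, and it suffices to show that $\Gamma$ is not a conic. We use the following fact.

\begin{quote}
$(*)$ If $p$ lies on a conic, then the lines dual to the other points of the conic cross the line $p$ in the cyclic order of the conic.
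\end{quote}
The line $z=0$ is next to $y=j$ along $x=-j$, for every $|j|\le L$. If $\Gamma$ were a conic, $(*)$ would place all these lines $y=j$ within two steps of $z=0$ in the cyclic order of $P\cap\Gamma$. This is impossible.

Give $v$ the \emph{label} $C(v)$, and let $S_C$ be the set of blue lines that contain a vertex labeled $C$. The lines through any ten consecutive vertices of a segment determine the label. So two labeled vertices at most $L$ edges apart on a blue line have the same label.

We also have $|S_C\cap S_{C'}|\le9$ for $C\ne C'$. This is B\'ezout's theorem, unless $C$ and $C'$ contain the same conic. In that case suppose $q\in S_C\cap S_{C'}$. For each of the two cubics, $q$ is the middle term of a progression of length $2L+1$. By $(*)$, its terms are consecutive in $P\cap\Gamma$, apart from at most one omitted point. The two progressions therefore share five consecutive terms $z_1,\dots,z_5$, up to reversal. The linear components of $C$ and $C'$ both contain the distinct points $z_1z_4\cap z_2z_3$ and $z_2z_5\cap z_3z_4$. Hence $C=C'$, a contradiction.

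\begin{lemma}\label{glue}
Let some vertices of a simple arrangement of $n$ lines be labeled. Suppose that for any two distinct labels at most nine lines carry both. Suppose also that the lines can be cut into at most $n^2/m_0$ intervals, each carrying at most one label. Then we can erase the labels of $O(n^2/m_0^{1/3})$ vertices so that every line carries at most one label.
\end{lemma}

\pf We may assume that $m_0$ is large. We treat $m=2m_0,4m_0,\dots$ in turn, and maintain a partition of the lines into $O(n^2/m)$ intervals, each carrying at most one label.

By the cutting lemma \cite[Chapter 4]{Mat02}, the plane is covered by $O(n^2/m^2)$ closed, possibly unbounded, triangles, each meeting at most $m$ lines. (As the arrangement is simple, only $O(1)$ lines can touch a triangle without entering it.) Partition the lines into $O(n^2/m)$ \emph{pieces}, each assigned to a triangle containing it, with at most one piece for each line and triangle. The common refinement of this partition and the previous one has $O(n^2/m)$ intervals. Simultaneously erase the labels in all of these intervals that contain fewer than $h=10m^{2/3}$ labeled vertices. This affects $O(n^2/m^{1/3})$ vertices.

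Call a label \emph{frequent} in a triangle $\Delta$ if at least $h$ of the lines meeting $\Delta$ carried it originally. Any label that survives on a piece assigned to $\Delta$ is frequent in $\Delta$. There are fewer than $q=\lceil m^{1/3}\rceil$ frequent labels, since $qh-9\binom q2>m$. So $O(m^{2/3})$ lines carry two of them. Erase all labels on the pieces of these lines assigned to $\Delta$. This affects $O(m^{5/3})$ vertices for each triangle, and $O(n^2/m^{1/3})$ in total. Every piece now carries at most one label, and the pieces form the new partition.

When $m$ first reaches $n$, use the whole plane as the only cell and the whole lines as pieces, and stop. The losses form a geometric series. \bbox

\medskip
Apply the lemma with $m_0=\Omega(L)$. There remain $\Omega(n^2)$ labeled vertices, and each line carries at most one label. If $V_C$ vertices and $n_C$ lines carry the label $C$, then $V_C\le n_C^2$, and so $\sum V_C\le n\max V_C^{1/2}$. Thus one cubic $C$ is the label of $\Omega(n^2)$ vertices. We fix $C$ from now on.

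\subsection{Fitting almost all the points into the curve}

Put $A=P\cap\Gamma^\circ$ and $B=R\cap\Lambda^\circ$, and let $\F=(P\cup R)\setminus C$. By repeatedly deleting lines with few vertices labeled $C$, we find a set $\T\subset A$ with two properties. There are $\Omega(n^2)$ vertices labeled $C$ whose two blue lines are in $\T$. For every $t\in\T$ there are $\Omega(n)$ points $a\in A$ with $-a-t\in B$.

The next claim uses the translation argument of Elekes, Nathanson, and Ruzsa \cite{ENR00}. We need the following consequence of the Pach--Sharir theorem \cite{PS98}: $M$ real points and $M$ distinct irreducible plane curves of bounded degree have $O(M^{3/2-\varepsilon})$ incidences, where $\varepsilon>0$ depends only on the degree bound. By a generic projection, the same holds for curves in any fixed dimension.

\begin{claim}\label{secants}
There are $o(n^2)$ collinear triples of distinct points $t\in\T$, $x\in(P\cup R)\cap C$, and $q\in\F$.
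\end{claim}

\pf We may ignore $O(1)$ choices of $x$ or $q$. So assume that $x$ is non-singular and lies on a fixed component $\Delta\in\{\Gamma,\Lambda\}$. If $\Gamma$ is a cubic, only $O(1)$ complex lines meet it in a single point, and we assume that no $q$ lies on two of them.

For $q\in\F$ and $a\in A$, let $Z(q,a)\subset\Lambda\times\Delta$ be the complex curve traced by $(-a-t,x)$, where $t\in\Gamma$ and $x\in\Delta$ are distinct and collinear with $q$. It has bounded degree, and we claim that it is irreducible. If $C$ is reducible, this is because $x$ is a function of $t$. If $C$ is irreducible, the curve can split only if the projection of $C$ from $q$ is a cyclic cover of degree three. Such a cover is totally ramified over at least two points, which we have excluded.

Each curve arises from at most four pairs $(q,a)$. Indeed, the curve and $a$ determine $q$. If $\Delta=\Lambda$, the two points of $Z(q,a)$ above a generic $x$ have first coordinates that sum to $x-2a$, so the curve determines $2a$. If $\Delta$ is the conic and $Z(q,a)=Z(q',a')$ with $a\neq a'$, then the product $\sigma_q\sigma_{q'}$ of the involutions centered at $q$ and $q'$ is a non-trivial translation. Its set of complex fixed points is then equal both to $\Gamma\cap qq'$ and to $\Gamma\cap\Lambda$. This forces $q\in\Lambda$, which is false.

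Each triple $(t,x,q)$ gives $\Omega(n)$ incidences between the $O(n^2)$ points of $B\times((P\cup R)\cap\Delta)$ and the $O(n^2)$ curves, one for each $a\in A$ with $-a-t\in B$. There are $O(n^{3-2\varepsilon})$ incidences, and hence $O(n^{2-2\varepsilon})$ triples. \bbox

\begin{claim}\label{few}
$|\F|=o(n)$.
\end{claim}

\pf Suppose that $|\F|=\Omega(n)$. All but $o(n^2)$ pairs in $\T\times\F$ cross at a non-exceptional vertex of $\A$. By Claim \ref{secants}, for all but $o(n^2)$ of these pairs the third line through the vertex is in $\F$. This gives condition (i) of Lemma \ref{fold}.

Mark the arcs that contain a vertex labeled $C$. No line of $\F$ meets the segments of such a vertex, so a marked arc contains at least $L$ edges of $\A$. There are therefore $O(n^2/L)=o(n^2)$ marked arcs, and (ii) holds by the choice of $\T$.

Lemma \ref{fold}(b) gives a triangular grid of size $5$ with $a_i,b_j\notin C$ and $c_k\in\Gamma$. By Claim \ref{chasles} it lies on a cubic. This cubic contains eleven points of $\Gamma$, and so contains $\Gamma$. It follows that $\Gamma$ is a conic and that all the $a_i$ and $b_j$ lie on one line. But the line $a_0b_0$ contains only three points of the grid. \bbox

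\subsection{The remaining points}

By Claim \ref{few}, $|A|=n-o(n)$. A line through two points of $A$ is pierced by a point of $B$ or of $\F$, and each red point pierces at most $n/2$ lines. Hence $-a-a'\in B$ for all but $o(n^2)$ pairs $a,a'\in A$, and $|B|=n+o(n)$.

We use the following form of \cite[Proposition A.5]{GT13}. If subsets $A$ and $B'$ of an abelian group have size $n+o(n)$, and $a+a'\in B'$ for all but $o(n^2)$ pairs $a,a'\in A$, then for some finite subgroup $H$ and some $x$, the sets $A$ and $B'$ differ from $x+H$ and $2x+H$, respectively, in $o(n)$ elements. We take $B'=-B$.

Suppose that $p\in P$ is not in $x+H$. The lines joining $p$ to the points of $P\cap(x+H)$ are pierced by distinct red points. So for $n-o(n)$ points $a\in P\cap(x+H)$, the line $pa$ contains a point $r$ of the coset $-2x+H$ of $\Lambda^\circ$. It then contains the point $a'=-a-r$ of $x+H$. At most six tangents of $\Gamma$ pass through $p$, so $a'\ne a$ with at most six exceptions. By general position, the points $a'\neq a$ are distinct and are not in $P$. But $x+H$ has only $o(n)$ points outside $P$. This contradiction shows that $P\subset x+H$.

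Finally, let $r\in-2x+H$. There are $n/2-o(n)$ lines through $r$ that contain two points of $P\setminus\{r\}$. If $r\notin R$, then these lines are pierced by distinct points outside $C$, contrary to Claim \ref{few}. So $-2x+H\subset R$, and our sets were not counterexamples after all. \bbox

\section{Proof of Lemma \ref{fold}}\label{sec:fold}

We lift the picture to the sphere, so that lines become great circles. Vertices, edges, and faces now refer to the arrangement of $\F$ alone. The \emph{apex} of a contact is its corner on two circles of $\F$. Distinct contacts have distinct apexes. The \emph{distance} $d(x,y)$ is the number of circles of $\F$ that strictly separate $x$ from $y$. We also view $\F$ as a set of points in an affine plane.

\begin{claim}\label{cs}
Let $t\ge1$.
\begin{enumerate}
\item[(a)] For a generic point $\omega$ of the sphere and a line $\lambda$ in the affine plane, there are $O(t^2)$ vertices within distance $t$ of $\omega$ whose two points of $\F$ are separated by $\lambda$.
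\item[(b)] There are $O(nt)$ vertices within distance $t$ of any generic great circle.
\end{enumerate}
\end{claim}

\pf We use the sampling method of Clarkson and Shor \cite{CS89}. Keep each circle of $\F$ independently with probability $1/(t+1)$.

A vertex as in (a) becomes a corner of the face containing $\omega$ with probability $\Omega(t^{-2})$. The corners of this face correspond to the edges of a convex polygon in the projective plane. At most four of these edges cross $\lambda$ or the line at infinity. This proves (a).

A vertex as in (b) becomes a corner of a face meeting the given circle with probability $\Omega(t^{-2})$. By the zone theorem \cite[Chapter 6]{Mat02}, the total size of these faces is linear in the size of the sample, so its expectation is $O(n/t)$. \bbox

\subsection{A point close to many circles}

\begin{claim}\label{hole}
There are a constant $\sigma>0$ and a point $\omega$ such that at least $\sigma n$ circles of $\T$ pass within distance $o(n)$ of $\omega$.
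\end{claim}

\pf Suppose that there are at least $\varphi n^2$ crossings between marked arcs, where $\varphi>0$ is fixed. Fix a large integer $k$ and put $r=4^k$. Implied constants will not depend on $k$.

We use Willard's partition \cite{W82}. Start with a triangle containing the points of $\F$. By the ham sandwich theorem, two lines split it into four convex cells, each containing a quarter of the points up to rounding. Repeat this in each cell, to depth $k$, choosing the lines generically. The cells of all depths have $O(r)$ corners in total. A generic line meets at most three of the four children of a cell, and hence $O(3^k)$ cells in all. Only $O(n^2/r)$ pairs of points lie in a common final cell. Call a contact \emph{separated} if its two points of $\F$ lie in different final cells.

Orient each circle of $\T$. Call an arc \emph{bad} if it is marked, or if its terminal point is not a corner of a separated contact. There are $O(n^2/r)$ bad arcs. Write the arcs of each circle as a sequence, and bisect it repeatedly, as evenly as possible, to obtain a binary tree of intervals. The length $|J|$ of an interval is its number of arcs. An interval is \emph{heavy} if at least half its arcs are bad. Discard the $O(n/r)$ circles that are heavy as a whole. This loses $O(n^2/r)$ crossings.

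Let $\mathcal J$ be the family of maximal heavy intervals on the other circles. These intervals are disjoint, they cover the marked arcs on these circles, and
\begin{equation}\label{length}
\sum_{J\in\mathcal J}|J|=O(n^2/r).
\end{equation}
Let $c(J)$ be the number of crossings of $J$ with intervals $J'\in\mathcal J$ such that $|J'|\le|J|$. For large $k$ we have $\sum c(J)\ge\varphi n^2/2$.

Choose a generic point $\omega_J$ next to $J$, in a face that $J$ crosses. Consider a crossing of $J$ with such a $J'$, and let $I$ be the smallest interval of the tree that strictly contains $J'$ and has $|I|\ge|J|$. Then $|I|\le3|J|$ and $I$ is not heavy. So $I$ meets at least $|J|/4$ separated contacts, whose apexes are within distance $4|J|$ of $\omega_J$. Each circle crosses $J$ at most twice. Thus there are at least $c(J)|J|/8$ such apexes.

Call a cell \emph{active} for $J$ if it contains a point of $\F$ whose circle has a vertex within distance $4|J|$ of $\omega_J$. Let $s(J)$ be the number of active cells. For each apex just counted, the two points of $\F$ are separated by one of the two lines that split some active cell. Claim \ref{cs}(a) bounds the number of these apexes by $O(s(J)|J|^2)$. Therefore
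\begin{equation}\label{cJ}
c(J)=O(s(J)|J|).
\end{equation}

The line dual to $\omega_J$ meets $O(3^k)$ cells. Consider an active cell that it misses, and move $\omega_J$ along a shortest path to a vertex that makes the cell active. The dual line first touches the cell at a corner $z$. Hence the circle dual to $z$ passes within distance $4|J|$ of $\omega_J$. We then say that $J$ is \emph{near} $z$.

Let $\beta>0$ be a small constant, and call $J$ \emph{short} if $|J|\le\beta n/r$. If a short interval is near $z$, then the apexes of all its contacts are within distance $5\beta n/r$ of the circle dual to $z$. By Claim \ref{cs}(b) and (i), the short intervals near $z$ have total length $O(\beta n^2/r)+o(n^2)$. We sum this over the $O(r)$ corners and use (\ref{length}) and (\ref{cJ}), to get
\[
\sum_{J\text{ short}}c(J)=O\big((3/4)^kn^2+\beta n^2\big)+o(n^2).
\]
Choose $\beta$, independently of $k$, so that this is at most $\varphi n^2/4$ for all large $k$.

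By (\ref{length}), there are $O(n/K)$ intervals longer than $Kn/r$, and each has $c(J)=O(n)$. For a suitable constant $K$, independent of $k$, they contribute at most $\varphi n^2/8$. There are only $O(n/\beta)$ intervals that are not short. So some $J$ has $|J|\le Kn/r$ and $c(J)\ge2\sigma n$, with $\sigma>0$ independent of $k$. At least $\sigma n$ circles then pass within distance $Kn/r$ of $\omega_J$. Now let $k\to\infty$ slowly. \bbox

\subsection{The arrangement around this point}

The \emph{level} of a vertex is its distance from $\omega$. Let $W_t$ be the set of vertices of level at most $t$, and let $N(t)$ be the number of circles of $\F$ that meet $W_t$. We will choose a large constant $M$ in terms of $\sigma$ and $m$, and then a small constant $\eta>0$. Since $N$ is increasing and $O(n)$, one of the first $O(1/\eta)$ numbers $t=\eta n,\eta^2n,\dots$ satisfies
\[
N(t)-N(\eta t)\le\eta n.
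\]
Fix this $t$, ignoring rounding, and note that $t=\Omega(n)$.

Each circle from Claim \ref{hole} has at least $t/2$ crossings with $\F$ within distance $3t/4$ of $\omega$. By (i), $W_t$ contains at least $\sigma nt/5$ apexes. As $|W_t|\le N(t)^2$, this implies $N(t)>4t$ for small $\eta$.

A theorem of Alon and Gy\H ori \cite{AG86} states that $N$ points in general position span at most $(t+1)N$ directed lines with at most $t$ points on their left, provided that $t+1<N/2$. In dual form it gives
\[
|W_t|\le(t+1)N(t).
\]

This bound is nearly attained. Along a circle, the levels of consecutive vertices differ by at most one. A circle with a vertex of level at most $\eta t$ has level greater than $t$ at the antipodal vertex. On each of the two half-circles between these vertices, select one vertex of each level in $(\eta t,t]$. There are at most $2(t+1)N(t)$ incidences between circles and $W_t$, and we have selected all but $O(\eta tn)$ of them.

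Call an edge \emph{flat} if its endpoints have the same level. At most one endpoint of a flat edge is selected on its circle. So there are $O(\eta tn)$ flat edges with endpoints in $W_t$. Similarly, there are $O(\eta tn)$ vertices of level exactly $t$.

If no edge within three steps of a vertex $v$ is flat, then every face $f$ at $v$ is a quadrilateral. To see this, call a corner of $f$ \emph{lateral} if exactly one of its two circles separates $f$ from $\omega$. By convexity, $f$ has at most two lateral corners. An edge of $f$ that is not flat has exactly one lateral endpoint. So the corners near $v$ are alternately lateral and not, which forces $|f|=4$.

Call an apex $z\in W_t$ \emph{good} if the following two conditions hold. All vertices within $20M$ steps of $z$ are in $W_t$ and lie on no flat edge. On the circle of $\T$ at $z$, the next $20M$ crossings with $\F$ in each direction are corners of contacts. All but $O_M(\eta tn)+o(n^2)$ of the apexes in $W_t$ are good. So for small $\eta$ there are at least $\sigma nt/10$ good apexes. Each is the center of a $5M$-grid, and this proves (a).

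The circle of $\T$ at a good apex follows a diagonal of this grid. Indeed, at each contact it passes from a face to the opposite face at the apex. It cannot cross the same circle again nearby, so its next apex is the opposite corner of the new face.

Count the pairs $(z,w)$ in which $z$ is a good apex and $w$ is a vertex of its $M$-grid. Every such $w$ lies in $W_t$, and $|W_t|=O(tn)$. So some $w$ has $\Omega(\sigma M^2)$ good apexes in its own $M$-grid, where the implied constant is independent of $M$. They lie on $\Omega(\sigma M)$ diagonals, each of which is followed by a circle of $\T$ throughout the $3M$-grid of $w$. After reflecting the indices if necessary, half of these diagonals have the form $\{u_i\cap v_j:i+j=h\}$, with $|h|\le2M$.

By Szemer\'edi's theorem \cite{Sz75}, a subset of fixed positive density in a long enough interval contains an arithmetic progression of length $2m+1$. So for large $M$ these values of $h$ include $h_0+dk$ for all $|k|\le m$, where $0<md\le2M$. Write $h_0=i_0+j_0$ with $|i_0|,|j_0|\le M$. Put $a_i=u_{i_0+di}$ and $b_j=v_{j_0+dj}$, and let $c_k$ be the circle following the diagonal $h_0-dk$. These satisfy (b). \bbox

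\section{A counterexample with six points}

We prove Theorem \ref{six} using the axes of the regular icosahedron. Let $\phi=(1+\sqrt5)/2$, and in homogeneous coordinates put
\begin{align*}
P&=\{(0,\pm1,\phi),\ (\phi,0,\pm1),\ (\pm1,\phi,0)\},\\
Q&=\{(\pm1,\pm1,1)\},\qquad R=Q\cup\{(1,0,0),(0,0,1)\}.
\end{align*}
The sets $P$ and $R$ are disjoint and have six points each. The sets $P$ and $Q$ are invariant under cyclic shifts and sign changes of the coordinates.

The three pairs that make up $P$ lie on the lines $x=0$, $y=0$, and $z=0$, and these lines contain no other points of $P$. Three points from different pairs have determinant $\phi^3\pm1\neq0$. So $P$ is in general position.

The three coordinate lines are pierced by $(1,0,0)$ and $(0,0,1)$. For $a,b\in\{1,-1\}$ we have
\[
(0,a,\phi)-\frac b\phi\,(\phi,0,b)=(-b,a,1)\in Q.
\]
By cyclic symmetry, $Q$ meets the other twelve lines determined by $P$. Thus $R$ pierces $P$.

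Suppose that a cubic form vanishes on $P\cup Q$. Group its monomials according to the parities of their three exponents. By invariance under sign changes, each of the four groups vanishes on $P\cup Q$ separately. The coefficient of $xyz$ is zero, because $(1,1,1)\in Q$. For the group $x(\alpha x^2+\beta y^2+\gamma z^2)$, the points $(1,1,1)$, $(\phi,0,1)$, and $(1,\phi,0)$ give
\[
\alpha+\beta+\gamma=0,\qquad \alpha\phi^2+\gamma=0,\qquad \alpha+\beta\phi^2=0.
\]
Since $1-\phi^2-\phi^{-2}=-2$, all three coefficients are zero. The other two groups vanish by cyclic symmetry. So no cubic contains $P\cup Q$. A projective transformation moves all twelve points into the affine plane. \bbox

\end{document}
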